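\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\diam}{diam}
\newcommand{\RCD}{\mathrm{RCD}}
\newcommand{\sn}{\mathfrak{s}}
\newcommand{\cs}{\mathfrak{c}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\step}[1]{\par\smallskip\noindent\textsc{Step #1:}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Sharp Li-Yau Estimate and Log-Sobolev Constant on $\RCD(K,N)$ Spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

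\begin{abstract}
We determine the optimal Li-Yau type estimate for extremal functions of the log-Sobolev functional, for every $K\in\mathbb{R}$ and $N\in[2,\infty)$.
It holds for all positive solutions of $-\Delta u=\alpha u\log u$ on an $\RCD(K,N)$ space, compact or not, and comes with a rigidity statement.
As applications, we obtain a sharp Harnack inequality and the exact range of $\alpha$ in which all solutions are constant under a diameter bound $D$.
It follows that the optimal log-Sobolev constant in terms of $K$, $N$ and $D$ equals the optimal spectral gap. For $K=0$ it is $\pi^2/D^2$.
\end{abstract}

\maketitle

\section{Introduction}
This work concerns the variational problem
\begin{equation}\label{eq:var}
\lambda(\alpha_1,\alpha_2):=\inf\left\{\int_X\Big(|\nabla f|^2+\alpha_1f^2-\frac{\alpha_2}{2}f^2\log f^2\Big)dm\colon f\in W^{1,2},\ \|f\|_2=1\right\}
\end{equation}
with $\alpha_2>0$. If $u$ is a positive extremal function, then $v=\log u+(\lambda-\alpha_1)/\alpha_2$ solves
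\begin{equation}\label{eq:v}
-\Delta v=|\nabla v|^2+\alpha v
\end{equation}
with $\alpha=\alpha_2$. Under a lower Ricci bound, we ask how large $v$ and $|\nabla v|$ can be, and how large $\alpha$ must be for a non-constant solution to exist.

On closed manifolds, extremal functions were constructed by Rothaus \cite{Rot}, and gradient estimates for them go back to Chung and Yau \cite{CY} and Wang \cite{Wang}. Drapeau and Yin \cite[Theorem 4.1]{DY} extended Wang's estimate to compact $\RCD^*(K,N)$ spaces with $N>2$. For all $\beta\in(0,1)$, it reads
\begin{equation}\label{eq:DY}
|\nabla v|^2+(\alpha-\beta K)v\le\frac{N\alpha(1-\beta)}{4\beta}\left(1-\frac{\beta((2-\beta)K-\alpha)}{2\alpha(1-\beta)}\right)^2 .
\end{equation}
For $K=0$ the best choice is $\beta=2/3$, and the resulting bound $N\alpha/2$ is attained by a Gaussian on $\mathbb{R}^N$. For $K\neq0$, even the infimum over $\beta$ is not optimal, see Remark \ref{rem:compare}. Related estimates were given by Ma \cite{Ma} and Yang \cite{Yang} on noncompact manifolds, and by Lu \cite{Lu} for subcritical equations on $\RCD^*(K,N)$ spaces.

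Sharp gradient bounds are usually comparisons with a one-dimensional solution. This idea is due to Kr\"oger \cite{Kro} and Bakry and Qian \cite{BQ} for eigenfunctions, and was carried over to $\RCD$ spaces by Jiang and Zhang \cite{JZ}. For nonlinear equations on manifolds, Andrews and Xiong \cite{AX} obtain comparisons by continuation along a given family of barriers, and Espinar, Gonz\'alez-Ib\'a\~nez and Mar\'in \cite{EGM} treat Dirichlet problems. The closest result to ours is that of Sun \cite{Sun}. On smooth manifolds and for $K<0$, it compares positive solutions of $-\Delta u=f(u)$ with the highest radial solution on hyperbolic space, with rigidity. It requires $f>0$ and $f(0)=f'(0)=0$, as for subcritical powers. This excludes $\alpha u\log u$, which changes sign and is not Lipschitz at $0$.

Our first main result, Theorem \ref{thm:main}, gives the optimal form of \eqref{eq:DY} for every sign of $K$ and without compactness. Let $\phi$ be the radial solution of \eqref{eq:v} on the $(K,N)$ model space with the largest value at the pole. Then every solution on every $\RCD(K,N)$ space satisfies
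\begin{equation}\label{eq:intro}
\inf\phi\le v\le\phi(0)\qquad\text{and}\qquad|\nabla v|\le|\phi'|\big(\phi^{-1}(v)\big)\quad m\text{-a.e.}
\end{equation}
This cannot be improved at any value of $v$, even among compact spaces. For $K>0$ the lower bound is finite. Theorem \ref{thm:rigid} shows that $\phi(0)$ is attained only at the vertex of a volume cone.

The proof rests on the function $Q(t)$ that records the largest value of $|\nabla v|^2$ at level $t$. We show that $Q$ is itself the squared gradient of a solution on a weighted interval, which has the same curvature-dimension bound and is no longer than $\diam X$. This moves the whole problem to dimension one, where we slide radial solutions down onto $Q$.

The same reduction gives our second main result, Theorem \ref{thm:liouville}. Let $\Lambda_{K,N,D}$ be the optimal lower bound for the spectral gap when $\diam X\le D$, see \cite{ZY,Kro,BQ,JZ}. Then \eqref{eq:v} has only the zero solution for $\alpha\le\Lambda_{K,N,D}$, and this range is sharp. In \cite[Corollary 5.4]{DY}, constancy of extremal functions is obtained for $K>0$ and $\alpha\le KN/(N-1)$, which is the case of maximal $D$. As a consequence,
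\begin{equation}\label{eq:LSI}
\Lambda_{K,N,D}\int_Xf^2\log f^2\,dm\le2\int_X|\nabla f|^2dm\qquad\text{whenever } m(X)=\|f\|_2=1,
\end{equation}
and the constant is optimal. Lower bounds for the log-Sobolev constant in terms of the diameter appear in \cite{CY,Wang}. Cavalletti and Mondino \cite{CMo} express the optimal one as an infimum over one-dimensional densities, which is explicit for $K>0$ and maximal $D$. Calderon \cite{Cal} determines it for $N=\infty$ up to numerical factors. To our knowledge, its exact value was not known otherwise, even for $K=0$. Our argument adapts the two-point method of Andrews and Clutterbuck \cite{AC}.

Section 2 collects the calculus tools and the model spaces. Section 3 proves positivity, and Section 4 contains the sharp estimate and its rigidity. The applications are in Section 5. Two appendices treat a maximum principle and the radial equation.

\section{Preliminaries and notation}
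Throughout, $K\in\mathbb{R}$, $N\in[2,\infty)$ and $\alpha>0$. The space $(X,d,m)$ is an $\RCD(K,N)$ space with full support and more than one point. This condition is equivalent to $\RCD^*(K,N)$, see \cite{CMi,Li}. We write $d_o:=d(o,\cdot)$ and $F(s):=\alpha s\log|s|$, with $F(0)=0$.

\subsection{Laplacian and calculus tools}
We use the following standard facts \cite{Stu,AGS,Gig}. The space $X$ is proper and geodesic, spheres are $m$-negligible, and the volume of balls grows at most exponentially. One has $|\nabla d_o|=1$ $m$-a.e. A locally Lipschitz function with $|\nabla f|\le L$ $m$-a.e.\ is $L$-Lipschitz.

For $f\in W^{1,2}_{loc}$ and $G\in L^1_{loc}$, we write $\Delta f\ge G$ on an open set if
\[
-\int\langle\nabla f,\nabla\eta\rangle\,dm\ge\int G\eta\,dm
\]
for all non-negative $\eta\in W^{1,2}\cap L^\infty$ compactly supported in that set. The relations $\Delta f\le G$ and $\Delta f=G$ are understood likewise. The chain and Leibniz rules hold for locally bounded functions \cite[Lemma 3.2]{ZZ}.

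\begin{definition}
A \emph{solution} is a locally Lipschitz function $v\colon X\to\mathbb{R}$ satisfying \eqref{eq:v} on $X$. Equivalently, $u=e^v$ satisfies $-\Delta u=F(u)$.
\end{definition}

\begin{lemma}[{\cite[Lemma 3.4 and Theorem 3.5]{ZZ}}]\label{lem:bochner}
Let $f\in W^{1,2}_{loc}$ and $\Delta f=G\in L^\infty_{loc}$. Then $f$ has a locally Lipschitz representative. If also $G\in W^{1,2}_{loc}$, then $|\nabla f|^2\in W^{1,2}_{loc}\cap L^\infty_{loc}$ and
\[
\tfrac12\Delta|\nabla f|^2\ge G^2/N+\langle\nabla f,\nabla G\rangle+K|\nabla f|^2 .
\]
\end{lemma}

\subsection{Model spaces}
Put $k:=K/(N-1)$. Let $\sn$ solve $\sn''+k\sn=0$ with $\sn(0)=0$ and $\sn'(0)=1$, and let $\cs:=\sn'$. Set $R:=\pi/\sqrt k$ if $K>0$ and $R:=\infty$ otherwise, so that $\diam X\le R$. Define
\[
h_0:=\sn^{N-1},\quad H_0:=h_0'/h_0\ \text{ on }(0,R),\qquad h_1:=\cs^{N-1},\quad H_1:=h_1'/h_1\ \text{ on }(-R/2,R/2).
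\]
Note that $H_0'=-(N-1)/\sn^2<0$ and that $H_1$ is odd. The \emph{model space} $I_{K,N}$ is the closure of $(0,R)$ with the measure $h_0\,dr$. For finite $D\le R$, let $I_{K,N,D}$ be $[-D/2,D/2]$ with the normalized measure proportional to $h_1\,dr$. These spaces and their closed subintervals are $\RCD(K,N)$. We set
\begin{equation}\label{eq:gap}
\Lambda_{K,N,D}:=\inf\left\{\frac{\int_0^{D/2}\omega'^2h_1\,ds}{\int_0^{D/2}\omega^2h_1\,ds}\colon\omega\not\equiv0\text{ Lipschitz},\ \omega(0)=0\right\}.
\end{equation}
Extending $\omega$ by a constant shows that $\Lambda_{K,N,D}$ is non-increasing in $D$. One has $\Lambda_{0,N,D}=\pi^2/D^2$, and $\Lambda_{K,N,R}=KN/(N-1)$ for $K>0$.

The Laplacian comparison theorem \cite{Gig} says that, for a non-increasing $C^2$ function $U$,
\begin{equation}\label{eq:lap}
\Delta U(d_o)\ge(U''+H_0U')(d_o)\qquad\text{on }\{0<d_o<R\}.
\end{equation}
If the right-hand side is bounded and $|U'(r)|\le C\operatorname{dist}(r,\{0,R\})$, then \eqref{eq:lap} holds on all of $X$. Indeed, cutting off a test function at distance $\varepsilon$ from $\{d_o\in\{0,R\}\}$ produces an error bounded by a multiple of the measure of a shrinking annulus.

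We also need the Riccati comparison in the following form.

\begin{lemma}\label{lem:riccati}
Let $b-a\le R$ and let $H\in BV_{loc}(a,b)$ satisfy
\begin{equation}\label{eq:riccati}
H'\le-K-H^2/(N-1)
\end{equation}
as measures. Let $a<x<y<b$ and $s:=(y-x)/2$. Then
\begin{enumerate}[label=(\roman*)]
\item $H(y\pm)\le H_0(y-x)$ and $H(x\pm)\ge-H_0(y-x)$;
\item $H(x+)-H(y-)\ge-2H_1(s)$, with equality only if $H=H_1(\cdot-x-s)$ a.e.\ on $(x,y)$.
\end{enumerate}
In particular, $H$ is bounded above near $b$ and bounded below near $a$.
\end{lemma}
\begin{proof}
If $g''+kg=0$, then \eqref{eq:riccati} gives
\[
\big(g^2H-(N-1)gg'\big)'\le-\frac{(gH-(N-1)g')^2}{N-1}.
\]
Integrate from $x$ to $y$, with $g=\sn(\cdot-x)$ and $g=\sn(y-\cdot)$ for (i), and with $g=\cs(\cdot-x-s)$ for (ii).
\end{proof}

\section{Positivity of non-negative solutions}
The results of this section allow us to pass from $u$ to $\log u$.

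\begin{theorem}\label{thm:pos}
Let $u\in W^{1,2}_{loc}\cap L^\infty_{loc}$ be non-negative, not identically zero, and satisfy $-\Delta u=F(u)$. Then $u$ is locally Lipschitz and positive, and $\log u$ is a solution.
\end{theorem}

\begin{corollary}\label{cor:ext}
Let $X$ be compact with $m(X)=1$, and let $\alpha_2>0$. Then \eqref{eq:var} has non-negative extremal functions. Each such $u$ is positive, and $\log u+(\lambda-\alpha_1)/\alpha_2$ is a solution with $\alpha=\alpha_2$.
\end{corollary}

The corollary is stated in \cite[Theorem 3.2 and Corollary 3.3]{DY}. We take from there the existence and boundedness of $u$ and the equation $-\Delta u=\alpha_2u\log u+(\lambda-\alpha_1)u$, using that $X$ is $\RCD(K,N')$ for all $N'>N$. We do not rely on the positivity proof in \cite[Lemma 3.5]{DY}, since in its energy estimate the term $\int\eta|\nabla u|^2dm$ should carry the opposite sign. We use instead a barrier argument in the spirit of V\'azquez \cite{Vaz}.

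\begin{lemma}\label{lem:smp}
Let $z\ge0$ be locally Lipschitz with $\Delta z\le-F(z)$ on $X$. Then $z\equiv0$ or $z>0$ everywhere.
\end{lemma}
\begin{proof}
We may assume $K\le0$. Suppose that $z\ge c>0$ on some ball $\bar B(o,r_0)$, and let $\zeta:=e^{-Ad_o^2}$. For $A$ large we have $e^{-Ar_0^2}\le\min\{c,1/e\}$, and by \eqref{eq:lap},
\[
\Delta\zeta\ge\big(4A^2d_o^2-2A-2AH_0(r_0)d_o\big)\zeta\ge\alpha Ad_o^2\zeta=-F(\zeta)\qquad\text{on }\{d_o>r_0\}.
\]
For $\varepsilon>0$, let $\eta:=(\zeta-z-\varepsilon)_+$ on $\{d_o>r_0\}$ and $\eta:=0$ elsewhere. It is Lipschitz and compactly supported in $\{d_o>r_0\}$. Where $\eta>0$ we have $z<\zeta\le1/e$, and $F$ decreases on $[0,1/e]$. Hence
\[
-\int|\nabla\eta|^2dm\ge\int\big(F(z)-F(\zeta)\big)\eta\,dm\ge0 .
\]
So $\eta\equiv0$. Letting $\varepsilon\to0$ gives $z\ge\zeta>0$ outside the ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pos} and Corollary \ref{cor:ext}]
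The theorem follows from Lemma \ref{lem:bochner}, Lemma \ref{lem:smp} and the chain rule. For the corollary, apply it to $e^{(\lambda-\alpha_1)/\alpha_2}u$.
\end{proof}

\section{Sharp Li-Yau type inequality}
If $K>0$ and $\alpha\le KN/(N-1)$, the only solution is $v\equiv0$, see Theorem \ref{thm:liouville}. The next theorem covers all other parameters.

\begin{theorem}\label{thm:main}
Let $\alpha>\max\{0,KN/(N-1)\}$. Among the solutions on $I_{K,N}$ there is one, denoted by $\phi$, whose value $M_+:=\phi(0)$ is largest. It satisfies
\[
\phi''+H_0\phi'+\phi'^2+\alpha\phi=0\quad\text{and}\quad\phi'<0\qquad\text{on }(0,R).
\]
Moreover $M_-:=\inf\phi<0<M_+$, and $M_-$ is finite exactly when $K>0$. Define $\Psi$ on the range of $\phi$ by $\Psi(\phi(r)):=\phi'(r)^2$.
\begin{enumerate}[label=(\roman*)]
\item Every solution $v$ on every $\RCD(K,N)$ space satisfies
\begin{equation}\label{eq:main}
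M_-\le v\le M_+\qquad\text{and}\qquad|\nabla v|^2\le\Psi(v)\quad m\text{-a.e.},
\end{equation}
and $\phi^{-1}\circ v$ is $1$-Lipschitz.
\item The estimate is an equality for $v=\phi$, and it remains optimal among compact spaces. For every $t\in(M_-,M_+)$ and $\varepsilon>0$, there is a $C^1$ solution on a compact $\RCD(K,N)$ interval with $|\nabla v|^2>\Psi(t)-\varepsilon$ at a point where $v=t$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:rigid}
Let $\alpha$ be as in Theorem \ref{thm:main}.
\begin{enumerate}[label=(\roman*)]
\item Let $o\in X$. There is a solution with $v(o)=M_+$ if and only if, for some $c>0$,
\begin{equation}\label{eq:cone}
m(B(o,r))=c\int_0^rh_0\,ds\qquad\text{for all }r\in(0,R).
\end{equation}
In this case $v=\phi(d_o)$.
\item Let $X$ be compact and $v$ a solution. Then either $M_-<\min v\le\max v<M_+$ and $|\nabla v|^2\le\Psi(v)-\varepsilon$ $m$-a.e.\ for some $\varepsilon>0$, or else $K>0$, $X$ is a spherical suspension of diameter $R$, and $v=\phi(d_o)$ for some $o\in X$.
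\end{enumerate}
\end{theorem}

For an $N$-dimensional Riemannian manifold with its volume, \eqref{eq:cone} characterizes the simply connected space form. For $K=0$ it makes $X$ a metric measure cone \cite{DPG}.

The proof has three parts. We first derive a rough bound from the Bochner inequality. We then reduce the problem to an interval. Finally we compare with the radial solutions constructed in Appendix \ref{app:ode}. The first two parts are valid for every $\alpha>0$.

Let $v$ be a solution and $w:=|\nabla v|^2$. Lemma \ref{lem:bochner} applied to $e^v$ shows that $w\in W^{1,2}_{loc}\cap L^\infty_{loc}$. We claim that, for every $c\in\mathbb{R}$,
\begin{equation}\label{eq:Bc}
\tfrac12\Delta w\ge\tfrac1N\big((c-1)w-\alpha v\big)^2-c^2w^2-(c+1)\langle\nabla v,\nabla w\rangle+(K-\alpha)w .
\end{equation}
For $c=0$ this is Lemma \ref{lem:bochner} for $v$. For $c\ne0$ we change variable, as in \cite{BQ}, and apply that lemma to $z:=e^{cv}/c$. Here $|\nabla z|^2=e^{2cv}w$ and $\Delta z=e^{cv}(\Delta v+cw)$, so that
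\[
\tfrac12\Delta|\nabla z|^2-\langle\nabla z,\nabla\Delta z\rangle=e^{2cv}\Big(\tfrac12\Delta w-\langle\nabla v,\nabla\Delta v\rangle+c\langle\nabla v,\nabla w\rangle+c^2w^2\Big).
\]
Substituting $\Delta v=-w-\alpha v$ gives \eqref{eq:Bc}.

\begin{lemma}\label{lem:rough}
If $\kappa>0$ and $\kappa\ge-2K$, then $w+(\alpha+\kappa)v\le N(\alpha+\kappa)^2/(2\alpha)$ $m$-a.e.
\end{lemma}
\begin{proof}
Put $g:=w+(\alpha+\kappa)v$ and $\gamma:=2/(N(\alpha+\kappa)^2)$. By \eqref{eq:Bc} with $c=0$,
\[
\Delta g\ge\gamma(\alpha g+\kappa w)^2+(2K+\kappa)w-\alpha g-2\langle\nabla v,\nabla g\rangle .
\]
Let $f:=g-1/(\gamma\alpha)$. On $\{f>0\}$ the right-hand side is at least
\[
\gamma\alpha^2f^2+2\gamma\alpha\kappa wf-2\sqrt w\,|\nabla f|.
\]
Lemma \ref{lem:mp} with $b=2\sqrt w$ gives $f\le0$.
\end{proof}

Define the \emph{profile} of $v$ by
\[
Q(t):=\lim_{\varepsilon\searrow0}\ \esssup_{\{|v-t|<\varepsilon\}}w,\qquad t\in\mathbb{R},
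\]
where the supremum over the empty set is $0$. It is upper semicontinuous. Considering intervals with rational endpoints shows that $w\le Q(v)$ $m$-a.e. By Lemma \ref{lem:rough}, $v$ is bounded above and
\begin{equation}\label{eq:growth}
Q(t)\le(C_0-C_1t)_+\qquad\text{for some }C_0,C_1>0.
\end{equation}

For a positive function $P=P(t)$, set $\theta:=P+\alpha t+P'/2$ and
\[
\E[P]:=\frac{\theta^2}{N-1}+\frac12\theta P'-P\theta'+KP .
\]
To interpret this operator, let $\psi=\psi(r)$ solve $\psi'=-\sqrt{P(\psi)}$ and let $H:=\theta/\sqrt P$. We regard $H$ as a function of either $t$ or $r$, through $t=\psi(r)$. Since $\psi''=P'/2$, a direct computation gives
\begin{equation}\label{eq:dictionary}
\psi''+H\psi'+\psi'^2+\alpha\psi=0\qquad\text{and}\qquad\E[P]=P\Big(\frac{dH}{dr}+\frac{H^2}{N-1}+K\Big).
\end{equation}

\begin{proposition}\label{prop:profile}
Let $v$ be a non-constant solution.
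\begin{enumerate}[label=(\roman*)]
\item $Q$ is continuous on $\mathbb{R}$. On $\{Q>0\}$ it is locally semiconvex and $\E[Q]\le0$ a.e.
\item Let $J$ be a component of $\{Q>0\}$, and let $\psi\colon(a,b)\to J$ be a bijection with $\psi'=-\sqrt{Q(\psi)}$. Then $b-a\le\diam X$, and $p:=-\psi'$ is locally Lipschitz with
\begin{equation}\label{eq:p}
p'=p^2+\alpha\psi-Hp,
\end{equation}
where $H\in BV_{loc}(a,b)$ satisfies \eqref{eq:riccati}.
\item The set $\{Q>0\}$ is $(\inf v,\sup v)$, possibly with the point $0$ removed. If $X$ is compact, it is $(\min v,\max v)$ and contains $0$.
\end{enumerate}
\end{proposition}
\begin{proof}
\step{1} We show that $\E[P](t_0)\le0$ whenever $P$ is $C^2$ and $P\ge Q$ near $t_0$, with $P(t_0)=Q(t_0)=:q_0>0$.

Suppose that $\E_0:=\E[P](t_0)>0$. Adding $(t-t_0)^4$ to $P$ and changing it away from $t_0$, we may assume that $P\in C^2(\mathbb{R})$ and $P-Q\ge\min\{(t-t_0)^4,1\}$. For $\varepsilon\in(0,q_0)$ let $f:=w-P(v)+\varepsilon$, so that $f\le\varepsilon$. By \eqref{eq:Bc},
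\[
\tfrac12\Delta f\ge\Theta(v,w)-(c+1)\langle\nabla v,\nabla f\rangle,
\]
where
\begin{align*}
\Theta(t,q):={}&\tfrac1N\big((c-1)q-\alpha t\big)^2-c^2q^2-(c+1)P'(t)q+(K-\alpha)q\\
&-\tfrac12P''(t)q+\tfrac12P'(t)(q+\alpha t).
\end{align*}
Choose $c$ such that $cq_0=-\theta/(N-1)-P'/2$, with $\theta$ and $P'$ evaluated at $t_0$. Then
\[
(c-1)q_0-\alpha t_0=-\frac{N\theta}{N-1}\qquad\text{and}\qquad-c^2q_0^2-cP'q_0=\frac{P'^2}{4}-\frac{\theta^2}{(N-1)^2},
\]
which gives $\Theta(t_0,q_0)=\E_0$.

On $\{f>0\}$ we have $P(v)-\varepsilon<w\le Q(v)\le P(v)$ a.e. So $(v,w)$ is uniformly close to $(t_0,q_0)$ there when $\varepsilon$ is small. For such $\varepsilon$, the lower bound for $\Delta f$ is at least $\E_0-b|\nabla f|$ on $\{f>0\}$, with a constant $b$. Since $f\le\varepsilon$, Lemma \ref{lem:mp} applies and gives $f\le0$. Thus $Q(t_0)\le q_0-\varepsilon$, a contradiction.

\step{2} We prove (i). Let $\chi\in C^2$ touch $Q^2$ from above at $t_0$. If $Q(t_0)=0$, then $\chi$ has a local minimum at $t_0$, so $\chi''(t_0)\ge0$. Otherwise Step 1 applies to $P=\sqrt\chi$, and expanding $\E[P]\le0$ at $t_0$ gives
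\[
\tfrac14\chi''\ge\tfrac12PP''\ge\tfrac14P'^2+\tfrac12(\alpha t_0-P)P'+(K-\alpha)P\ge-\tfrac14(\alpha t_0-P)^2+(K-\alpha)P .
\]
By \eqref{eq:growth}, we obtain $\chi''(t_0)\ge-C$ for $t_0$ in any given bounded interval. Hence the upper semicontinuous function $Q^2+Ct^2/2$ is convex on that interval. Indeed, if it exceeded a chord, a strictly concave parabola would touch it from above.

So $Q$ is continuous, and locally semiconvex where it is positive. At almost every such point it has a second order expansion, and Step 1 gives $\E[Q]\le0$ there.

\step{3} We prove (ii). By (i), $Q'$ is locally $BV$ on $J$ and the singular part of $Q''$ is non-negative. So $H$ is locally $BV$, and the singular part of $dH/dr$ is non-positive because $\psi$ decreases. Now \eqref{eq:dictionary} gives \eqref{eq:p} and \eqref{eq:riccati}.

Let $G_\varepsilon$ be a primitive of $(Q+\varepsilon)^{-1/2}$. Then $|\nabla G_\varepsilon(v)|\le1$, so $G_\varepsilon(v)$ is $1$-Lipschitz. By (i), $J\subset(\inf v,\sup v)$, so $v$ takes every value in $J$. Letting $\varepsilon\to0$ gives $b-a=\int_JQ^{-1/2}dt\le\diam X$.

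\step{4} We prove (iii). If $Q$ vanished on a subinterval of $(\inf v,\sup v)$, the truncation of $v$ to that subinterval would be non-constant with zero gradient. So $\{Q>0\}$ is dense in $(\inf v,\sup v)$.

Let $J=(t_-,t_+)$ be a component. Then $p\to0$ at $a$, and also at $b$ if $t_-$ is finite. Recall from Lemma \ref{lem:riccati} that $H$ is bounded below near $a$ and above near $b$. If $t_->0$, then \eqref{eq:p} gives $p'>0$ near $b$. If $t_+<0$, it gives $p'<0$ near $a$. Both contradict $p>0$. So $t_-\le0\le t_+$ for every component, which proves the first claim.

If $X$ is compact, then $a$, $b$ and $t_\pm$ are finite. Now $t_-=0$ would give $p'\ge-Cp$ near $b$, and $t_+=0$ would give $p'\le Cp$ near $a$. By Gr\"onwall's inequality, $p$ could not tend to $0$ at that end. So $t_-<0<t_+$.
\end{proof}

We turn to the comparison. For $M>0$, let $U_M$ solve
\begin{equation}\label{eq:U}
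(h_0U')'=-h_0F(U)\ \text{ on }(0,R),\qquad U(0)=e^M,\quad U'(0)=0 .
\end{equation}
Let $(0,r_1)$ be the largest interval on which $U_M>0$ and $U_M'<0$. On it we set $\phi_M:=\log U_M$, and we define $\Psi_M$ on $J_M:=\phi_M((0,r_1))$ by $\Psi_M(\phi_M(r)):=\phi_M'(r)^2$. The coefficient $H$ associated with $\Psi_M$ is $H_0\circ\phi_M^{-1}$, so $\E[\Psi_M]=0$ by \eqref{eq:dictionary}.

\begin{lemma}\label{lem:contact}
Let $v$ be a non-constant solution with $\sup v\le M$ and $Q\le\Psi_M$ on $J_M$. Then either $Q=\Psi_M$ on $J_M$, or $\sup v<M$ and $Q<\Psi_M$ on $J_M$.
\end{lemma}
\begin{proof}
Let $Z:=\Psi_M-Q\ge0$. Near a zero of $Z$ in $J_M$, both $Q$ and $\Psi_M$ are positive and Lipschitz. Solving $\E[Q]\le0=\E[\Psi_M]$ for the second derivatives gives $Z''\le C(Z+|Z'|)$ there, in the sense of distributions. By the strong maximum principle \cite[Theorem 8.19]{GT}, the zero set of $Z$ is open. It is therefore empty or all of $J_M$.

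It remains to find a zero when $\sup v=M$. By Proposition \ref{prop:profile}, $Q>0$ just below $M$. For $t<t'<M$ close to $M$, Lemma \ref{lem:riccati}(i) and the monotonicity of $H_0$ give
\[
H(t)\le H_0\Big(\int_t^{t'}Q^{-1/2}\Big)\le H_0\Big(\int_t^{t'}\Psi_M^{-1/2}\Big).
\]
Letting $t'\nearrow M$ yields $H\le H_0\circ\phi_M^{-1}$, and the right-hand side is positive near $M$. By the definition of $H$,
\begin{equation}\label{eq:Z}
\tfrac12Z'+Z=(H_0\circ\phi_M^{-1})\sqrt{\Psi_M}-H\sqrt Q\qquad\text{a.e.},
\end{equation}
and this is non-negative near $M$. So $e^{2t}Z$ is non-decreasing there, and it tends to $0$ as $t\nearrow M$. Hence $Z=0$ just below $M$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathcal B$, $M_+$ and $\phi=\phi_{M_+}$ be given by Lemma \ref{lem:shoot}, which also provides the stated properties of $\phi$. That $M_+$ is the largest value follows from (i) applied on $I_{K,N}$. The only constant solution is $0$, so let $v$ be non-constant.

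\step{1} For $M>M_+$ we have $M\in\mathcal B$ and $J_M=(-\infty,M)$. We show that
\[
\mathcal S:=\{M>M_+\colon\sup v<M\text{ and }Q<\Psi_M\text{ on }(-\infty,M)\}
\]
is all of $(M_+,\infty)$. Since $Q=0$ above $\sup v$, only the levels $t\le\sup v$ matter. By \eqref{eq:growth} and Lemma \ref{lem:shoot}(i), $\mathcal S$ contains all large $M$.

The set $\mathcal S$ is open. Let $M_0\in\mathcal S$. At the point where $U_M=e^t$ we have $\Psi_M(t)=e^{-2t}U_M'^2$. So there is $c>0$ with $\Psi_M(t)\ge ce^{-2t}$ for all $t\le\sup v$ and all $M$ near $M_0$. By \eqref{eq:growth}, $Q<\Psi_M$ on a fixed half-line $(-\infty,-T]$. On $[-T,\sup v]$, $\Psi_M$ tends uniformly to $\Psi_{M_0}>Q$ as $M\to M_0$.

The set $\mathcal S$ is closed in $(M_+,\infty)$. A limit point $M$ satisfies the assumptions of Lemma \ref{lem:contact}. The alternative $Q=\Psi_M$ is excluded by \eqref{eq:growth}, because $\Psi_M$ grows exponentially at $-\infty$.

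\step{2} Let $M\searrow M_+$. By Lemma \ref{lem:shoot}(ii), we get $\sup v\le M_+$ and $Q\le\Psi$ on $(M_-,M_+)$. The latter extends to the finite endpoints by continuity.

If $K>0$, then $X$ is compact and $Q(M_-)=0$. Since $\{Q>0\}=(\min v,\max v)$ contains $0$ and $M_-<0$, we have $\min v\ge M_-$. This proves \eqref{eq:main}.

The function $\int_v^{M_+}(\Psi+\varepsilon)^{-1/2}dt$ is then $1$-Lipschitz, and it converges to $\phi^{-1}(v)$ as $\varepsilon\to0$.

\step{3} For $K>0$, assertion (ii) is clear because $I_{K,N}$ is compact. For $K\le0$, Lemma \ref{lem:compact} shows that, for $M<M_+$ close to $M_+$, the function $\phi_M$ is a solution on a compact interval $([0,b_M],h_0\,dr)$. As $M\nearrow M_+$, we have $b_M\to\infty$ and $\phi_M\to\phi$ in $C^1_{loc}$. Hence $\Psi_M(t)\to\Psi(t)$ for every $t<M_+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Let $U:=e^\phi$, $\bar u:=U(d_o)$ and $\nu:=(d_o)_\sharp m$. By \eqref{eq:lap} and Lemma \ref{lem:shoot}(iii), $\Delta\bar u\ge-F(\bar u)$ on $X$.

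\step{1} Suppose that $v(o)=M_+$. Theorem \ref{thm:main} gives $\phi^{-1}(v)\le d_o$, so $z:=e^v-\bar u\ge0$ and $z(o)=0$. As $F$ is superadditive on $[0,\infty)$,
\[
\Delta z\le F(\bar u)-F(\bar u+z)\le-F(z).
\]
Lemma \ref{lem:smp} gives $z\equiv0$, that is, $v=\phi(d_o)$. Testing the equation for $\bar u$ with functions of $d_o$ gives
\[
(U'\nu)'=-F(U)\nu=(U''+H_0U')\nu\qquad\text{on }(0,R)
\]
in the sense of distributions. Since $U'<0$, we get $\nu'=H_0\nu$, which is \eqref{eq:cone}.

Conversely, assume \eqref{eq:cone}. The non-negative functional $\Delta\bar u+F(\bar u)$ then vanishes on compactly supported Lipschitz functions of $d_o$. These dominate every test function, so $\phi(d_o)$ is a solution.

\step{2} Let $X$ be compact. We may assume $v$ non-constant, and we apply Lemma \ref{lem:contact} with $M=M_+$.

If $Q=\Psi$ on $(M_-,M_+)$, then $\max v=M_+$ and $\min v=M_-$. So $K>0$, and $v=\phi(d_o)$ by (i). Then $\diam X=R$, and $X$ is a spherical suspension by Ketterer's maximal diameter theorem \cite{Ket}.

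Otherwise $\max v<M_+$ and $Q<\Psi$ on $(M_-,M_+)$. Suppose that $\min v=M_-$, so that $K>0$. We argue as in Lemma \ref{lem:contact}, now with the lower bound in Lemma \ref{lem:riccati}(i). Near $M_-$ this gives
\[
H\ge-H_0(R-\phi^{-1})=H_0\circ\phi^{-1},
\]
and the right-hand side is negative. So \eqref{eq:Z} is non-positive there. As $Z(M_-)=0$, we get $Z\le0$ near $M_-$, a contradiction. Hence $\min v>M_-$, and $\Psi-Q$ has a positive minimum on the range of $v$.
\end{proof}

\begin{remark}\label{rem:compare}
For $K=0$, letting $\kappa\to0$ in Lemma \ref{lem:rough} gives $M_+\le N/2$. Since $N/2-\alpha r^2/4$ is a solution on $I_{0,N}$, it equals $\phi$, and $\Psi(t)=\alpha(N/2-t)$. This is \eqref{eq:DY} with $\beta=2/3$, now without compactness. For $K\ne0$ we have no closed formula for $\Psi$. By Theorem \ref{thm:main}(ii), it lies below every bound in \eqref{eq:DY}, and it is not their infimum.

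For $K>0$, each bound on $|\nabla v|^2$ from \eqref{eq:DY} is at least $(\alpha-K)|v|$ where $v<0$, whereas $\Psi(M_-)=0$.

For $K<0$, each bound on $|\nabla v|^2+\alpha v$ from \eqref{eq:DY} is at least $\sqrt{N|K|\alpha|v|}-N\alpha/4$ where $v<0$. In contrast,
\[
\Psi(t)+\alpha t\sim\sqrt{(N-1)|K|\alpha|t|}\qquad\text{as }t\to-\infty .
\]
To see this, note that the left-hand side equals $p'+H_0p$ with $p=-\phi'$. By Appendix \ref{app:ode}, $p'>0$ and $p\to\infty$. If $p'>2\alpha$ at a large $r$, then \eqref{eq:pp} gives $p''\ge pp'/2$ from there on, and $p$ blows up in finite time. So $p'$ is bounded, while $H_0\to\sqrt{(N-1)|K|}$.
\end{remark}

\section{Applications}
We begin with the sharp counterparts of the Harnack inequality and the two-sided bounds in \cite[Corollaries 5.1 and 5.3]{DY}.

\begin{corollary}\label{cor:harnack}
Let $\alpha>\max\{0,KN/(N-1)\}$. Every solution satisfies
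\[
v(y)\ge\phi\big(\min\{\phi^{-1}(v(x))+d(x,y),R\}\big)\qquad\text{for all }x,y\in X,
\]
with equality on $I_{K,N}$ for $v=\phi$ and $x\le y$. If $X$ is compact, $m(X)=1$, and $u$ is a non-negative extremal function of \eqref{eq:var} with $\alpha_2=\alpha$, then
\[
M_-\le\log u+\frac{\lambda-\alpha_1}{\alpha_2}\le M_+ .
\]
\end{corollary}
\begin{proof}
This follows from Theorem \ref{thm:main}(i) and Corollary \ref{cor:ext}.
\end{proof}

The next two results take the diameter into account.

\begin{theorem}\label{thm:liouville}
Let $\diam X\le D\le R$ with $D$ finite. If $0<\alpha\le\Lambda_{K,N,D}$, then the only solution on $X$ is $v\equiv0$. For every $\alpha>\Lambda_{K,N,D}$ there is a non-constant solution on $I_{K,N,D}$.
\end{theorem}

\begin{corollary}\label{cor:lsi}
Let $\diam X\le D\le R$ with $D$ finite, and let $m(X)=1$. Then \eqref{eq:LSI} holds for all $f\in W^{1,2}$ with $\|f\|_2=1$. No larger constant is valid on $I_{K,N,D}$. In particular, if $K=0$, then
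\[
\int_Xf^2\log f^2\,dm\le\frac{2D^2}{\pi^2}\int_X|\nabla f|^2dm .
\]
\end{corollary}

The idea is to compare two points at which the gradient has the same size, so that the quadratic term in \eqref{eq:v} cancels.

\begin{proof}[Proof of Theorem \ref{thm:liouville} and Corollary \ref{cor:lsi}]
Suppose that $\alpha\le\Lambda_{K,N,D}$ and that $v$ is a non-constant solution. Proposition \ref{prop:profile} provides $L\le D$ and $\psi\in C^1[0,L]$ such that $p=-\psi'$ is positive on $(0,L)$, vanishes at $0$ and $L$, and satisfies \eqref{eq:p}. Define
\[
\omega(s):=\frac12\max_{0\le x\le L-2s}\big(\psi(x)-\psi(x+2s)\big),\qquad 0\le s\le L/2 .
\]
This function is Lipschitz, vanishes at $0$, and is positive for $s>0$.

\step{1} We derive a differential inequality for $\omega$. Fix $s\in(0,L/2)$. The derivative in $x$ of the maximized expression is $p(x+2s)-p(x)$. It is positive at $x=0$ and negative at $x=L-2s$. So every maximizer $x$ is interior, and $p(x)=p(y)$ for $y:=x+2s$. For small $|\sigma|$,
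\begin{equation}\label{eq:touch}
\omega(s+\sigma)\ge\tfrac12\big(\psi(x-\sigma)-\psi(y+\sigma)\big),\qquad\text{with equality at }\sigma=0.
\end{equation}
When $s$ ranges over a compact subset of $(0,L/2)$, the points $x$ and $y$ stay in a compact subset of $(0,L)$, on which $\psi'$ is Lipschitz. Hence $\omega$ is locally semiconvex.

Let $\omega$ be twice differentiable at $s$. Then \eqref{eq:touch} gives $\omega'(s)=p(x)=p(y)$. Taking $\sigma<0$ in \eqref{eq:touch}, and using $\psi''=Hp-p^2-\alpha\psi$ and Lemma \ref{lem:riccati}(ii), we find
\begin{equation}\label{eq:omega}
\begin{aligned}
\omega''(s)&\ge\tfrac12\big(\psi''(x+)-\psi''(y-)\big)\\
&=\tfrac12\omega'(s)\big(H(x+)-H(y-)\big)-\alpha\omega(s)\ \ge\ -H_1(s)\omega'(s)-\alpha\omega(s).
\end{aligned}
\end{equation}
Thus $\mu:=(h_1\omega')'+\alpha h_1\omega$ is a non-negative measure on $(0,L/2)$.

\step{2} We show that $\mu=0$. As $s\to L/2$ we have $x\le L-2s\to0$, so $\omega'(s)=p(x)\to0$. Hence $h_1\omega\omega'$ tends to $0$ at both ends of $(0,L/2)$. By \eqref{eq:gap},
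\[
\int\omega\,d\mu=\int_0^{L/2}(\alpha\omega^2-\omega'^2)h_1\,ds\le(\alpha-\Lambda_{K,N,L})\int_0^{L/2}\omega^2h_1\,ds\le0 .
\]
So $\mu=0$, and equality holds throughout \eqref{eq:omega} for almost every $s$.

\step{3} We reach a contradiction. For almost every $s$, Lemma \ref{lem:riccati}(ii) now gives $H=H_1(\cdot-x-s)$ on $(x,y)$. Letting $s\to L/2$ yields $H=H_1(\cdot-L/2)$ on $(0,L)$.

We claim that $p$ is even about $L/2$. If $K\ne0$, then $H_1$ is injective, so $x+s=L/2$. Hence $p(L/2-s)=p(L/2+s)$ for almost every $s$. If $K=0$, then $H=0$ and $p''=2pp'-\alpha p$. Multiplying by $p$ gives $\int_0^Lp'^2=\alpha\int_0^Lp^2$. As $\alpha\le\pi^2/L^2$, the equality case of Wirtinger's inequality shows that $p$ is a multiple of $\sin(\pi r/L)$. This proves the claim.

Now write \eqref{eq:p} as
\[
p'+Hp-\alpha\big(\psi-\psi(L/2)\big)=p^2+\alpha\psi(L/2).
\]
The left-hand side is odd about $L/2$ and the right-hand side is even. So both vanish and $p$ is constant, which is impossible.

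\step{4} Take $\alpha_1=0$ and $\alpha_2=\Lambda_{K,N,D}$ in \eqref{eq:var}. By Corollary \ref{cor:ext} and the preceding steps, $u\equiv1$ is extremal. So $\lambda(0,\alpha_2)=0$, which is \eqref{eq:LSI}.

If \eqref{eq:LSI} holds with a constant $\alpha$, then linearizing at $f\equiv1$ shows that the spectral gap is at least $\alpha$. Odd extensions of the functions in \eqref{eq:gap} show that the spectral gap of $I_{K,N,D}$ is at most $\Lambda_{K,N,D}$. So for $\alpha>\Lambda_{K,N,D}$ we have $\lambda(0,\alpha)<0$ on that space. Its extremal functions are then non-constant, and Corollary \ref{cor:ext} gives a non-constant solution.
\end{proof}

\appendix
\section{A maximum principle}\label{app:mp}
The following lemma takes the place of the Omori-Yau type principle used in \cite{ZZ,DY}. It requires neither compactness nor a strict maximum. Testing with a power proportional to the radius is a familiar device, see for instance \cite{WZ}.

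\begin{lemma}\label{lem:mp}
Let $f\in W^{1,2}_{loc}\cap L^\infty_{loc}$ satisfy $\Delta f\ge G$ on $X$ with $G\in L^1_{loc}$. Suppose that, for some $\delta>0$ and some non-negative $b\in L^\infty_{loc}$,
\[
G\ge\delta f(f+b^2)-b|\nabla f|\qquad m\text{-a.e.\ on }\{f>0\}.
\]
Then $f\le0$ $m$-a.e.
\end{lemma}
\begin{proof}
Fix $o\in X$ and an integer $n\ge\max\{2,1/\delta\}$. Let $\eta\colon X\to[0,1]$ be $(1/n)$-Lipschitz, equal to $1$ on $B(o,n)$ and to $0$ outside $B(o,2n)$. Testing with $\eta^{2n+4}f_+^n$ gives
\begin{multline*}
n\int\eta^{2n+4}f_+^{n-1}|\nabla f_+|^2dm+\delta\int\eta^{2n+4}f_+^{n+1}(f_++b^2)\,dm\\
\le\int(b\eta+6)\,\eta^{2n+3}f_+^n|\nabla f_+|\,dm .
\end{multline*}
By Young's inequality, the right-hand side is at most the first term on the left plus
\[
\frac1{4n}\int(2b^2\eta^2+72)\,\eta^{2n+2}f_+^{n+1}dm .
\]
The term containing $b^2$ is absorbed. With $Y:=\eta^2f_+$, we are left with $\delta\int Y^{n+2}dm\le\frac{18}{n}\int Y^{n+1}dm$. H\"older's inequality and the exponential volume bound give
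\[
\|Y\|_{n+2}\le\frac{18}{\delta n}\,m(B(o,2n))^{1/(n+2)}\longrightarrow0\qquad\text{as }n\to\infty.
\]
If $f\ge\varepsilon>0$ on a bounded set of positive measure, then $\liminf_n\|Y\|_{n+2}\ge\varepsilon$, a contradiction.
\end{proof}

\section{The radial equation}\label{app:ode}
Here $\alpha>\max\{0,KN/(N-1)\}$. Near $r=0$, problem \eqref{eq:U} is solved by contraction, as $F$ is smooth near $e^M$. Elsewhere Osgood's criteria apply, since $F$ is locally log-Lipschitz and $|F(s)|\le C(1+|s|\log(2+|s|))$. So $U_M$ exists on $[0,R)$, is unique, and depends continuously on $M$ in $C^1_{loc}$. Integrating \eqref{eq:U} shows that $U_M'<0$ for $r>0$ as long as $U_M>1$.

Let $\mathcal B$ be the set of $M>0$ such that $U_M$ has a first zero $r_M<R$ and $U_M'<0$ on $(0,r_M]$. This set is open, and $r_M$ is continuous on it.

\begin{lemma}\label{lem:shoot}
\begin{enumerate}[label=(\roman*)]
\item All large $M$ belong to $\mathcal B$. For every $T\in\mathbb{R}$, we have $\inf_{t\le T}e^{2t}\Psi_M(t)\to\infty$ as $M\to\infty$.
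\item The number $M_+:=\inf\{M>0\colon(M,\infty)\subset\mathcal B\}$ is positive, and $r_M\to R$ as $M\searrow M_+$. The function $U:=U_{M_+}$ satisfies $U>0$ and $U'<0$ on $(0,R)$.
\item The function $\phi:=\log U$ is a solution on $I_{K,N}$. If $K\le0$, then $\phi$ and $\phi'$ tend to $-\infty$. If $K>0$, then $|U'(r)|\le C(R-r)$ and $-\infty<\phi(R)<0$.
\end{enumerate}
\end{lemma}
\begin{proof}
\step{1} As $M\to\infty$, the functions $e^{-M}U_M(r/\sqrt{\alpha M})$ converge in $C^1_{loc}$ to the solution of
\[
Y''+\frac{N-1}{r}Y'+Y=0,\qquad Y(0)=1,\quad Y'(0)=0.
\]
This Bessel-type function has a first zero $j$, and $Y'<0$ on $(0,j]$. So $M\in\mathcal B$ for large $M$. After rescaling, the part of $[0,r_M]$ where $U_M\le e^T$ shrinks to $j$. Hence $|U_M'|\ge c\,e^M\sqrt M$ on that part, which proves (i).

\step{2} We show that $M_+>0$. If $K\le0$, the energy $\frac12U_M'^2+\frac\alpha4U_M^2(2\log U_M-1)$ has derivative $-H_0U_M'^2\le0$. For $M\in\mathcal B$ it is positive at $r_M$, so
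\begin{equation}\label{eq:energy}
\phi_M'^2>\alpha(\tfrac12-\phi_M)\qquad\text{on }[0,r_M).
\end{equation}
At $r=0$ this gives $M>1/2$.

If $K>0$, then $(U_M-1)/M$ converges in $C^1_{loc}$, as $M\to0$, to the solution of $(h_0y')'=-\alpha h_0y$ with $y(0)=1$ and $y'(0)=0$. The function $q:=-y'$ solves $(h_0q')'+(H_0'+\alpha)h_0q=0$, and $\sn$ solves the same equation with $Nk$ in place of $\alpha$. Hence
\[
\big(h_0\sn^2(q/\sn)'\big)'=-(\alpha-Nk)h_0\sn q .
\]
If $q\ge0$ on $(0,R)$, then $(q/\sn)'\le-c/(h_0\sn^2)$ near $R$ with $c>0$. This forces $q/\sn\to-\infty$, which is absurd. So $y'>0$ at some point, and no small $M$ belongs to $\mathcal B$.

\step{3} Since $\mathcal B$ is open, $M_+\notin\mathcal B$. Let $\bar r:=\liminf_{M\searrow M_+}r_M$. Then $U\ge0$ and $U'\le0$ on $[0,\bar r)$. If $U'$ vanished at a point of $(0,\bar r)$, so would $U''$, and hence $F(U)$. By uniqueness $U$ would be constant, which is false. So $U'<0$ and $U>0$ on $(0,\bar r)$.

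If $\bar r<R$, then $U(\bar r)=0$, and $U'(\bar r)<0$ again by uniqueness. This would give $M_+\in\mathcal B$. So $\bar r=R$, which proves (ii).

\step{4} Let $K\le0$ and $p:=-\phi'$. If $\phi\ge1/2$ everywhere, then $p'=p^2+\alpha\phi-H_0p\ge\alpha/2-Cp$ for $r\ge1$. So $\liminf p>0$, which is incompatible with $\phi\ge1/2$. Thus $\phi<1/2$ eventually. The limit of \eqref{eq:energy} then gives $\phi\to-\infty$ and $p\to\infty$.

Let $K>0$. The flux $h_0U'=-\int_0^rh_0F(U)$ has a limit $\ell\le0$ at $R$. As $N\ge2$, the function $1/h_0$ is not integrable at $R$, so $\ell<0$ would make $U$ negative. Hence $\ell=0$ and $|U'|\le C(R-r)$. So $U$ solves $-\Delta U=F(U)$ on $I_{K,N}$, and $U(R)>0$ by Lemma \ref{lem:smp}. Finally, $\int_0^Rh_0F(U)=0$ forces $U(R)<1$.
\end{proof}

\begin{lemma}\label{lem:compact}
Let $K\le0$. For $M<M_+$ close to $M_+$, the derivative $U_M'$ has a first positive zero $b_M$, and $U_M>0$ on $[0,b_M]$. Moreover, $b_M\to\infty$ as $M\nearrow M_+$.
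\end{lemma}
\begin{proof}
\step{1} Let $[0,b)$ be the maximal interval on which $U_M>0$. Assume that $q:=-(\log U_M)'$ is positive on $(0,b)$ and that $\log U_M$ takes a negative value. We claim that $q'>0$.

Differentiating $q'=q^2+\alpha\log U_M-H_0q$ gives
\begin{equation}\label{eq:pp}
q''=(2q-H_0)q'-(H_0'+\alpha)q,
\end{equation}
that is, $(h_0U_M^2q')'=-(H_0'+\alpha)h_0U_M^2q$. Since $K\le0$, the function $H_0'$ increases strictly from $-\infty$. So $h_0U_M^2q'$ first increases from $0$ and then decreases strictly.

If $q'$ vanishes somewhere, it is therefore negative afterwards. Then $b=\infty$ and $q$ decreases to a limit. If this limit is positive, then $\log U_M\to-\infty$. If it is zero, then $q^2-H_0q\to0$. In both cases $\limsup q'<0$, which contradicts $q>0$. The claim follows. It applies in particular to $p=-\phi'$.

\step{2} Let $M<M_+$ be so close to $M_+$ that $\log U_M$ reaches a negative value while decreasing. Suppose that $q$ has no zero in $(0,b)$. By Step 1, $p'>0$ and $q'>0$. By \eqref{eq:pp} for $p$ and $q$, the Wronskian $W:=h_0UU_M(p'q-pq')$ satisfies
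\[
W'=h_0UU_M\,(p-q)(pq)'.
\]
At $r=0$ we have $W=0$ and $p/q\to M_+/M>1$. As long as $p>q$, the function $W$ increases, and hence so does $p/q$. Therefore $p>q$ on $(0,b)$, so $b=\infty$, and $W$ is positive and increasing.

On the other hand, $p'\le p^2+\alpha M_+$, and $p^2\le C(1+|\phi|)$ by Lemma \ref{lem:rough} on $I_{K,N}$. Thus
\[
W\le e^Mh_0Upp'\le Ch_0e^{\phi}(1+|\phi|)^{3/2}.
\]
The right-hand side tends to $0$, because $\phi(r)/r\to-\infty$ and $h_0$ grows at most exponentially. This contradiction shows that $b_M$ exists. Continuous dependence gives $b_M\to\infty$.
\end{proof}

\end{document}
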